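# Universal Optimality of Sensitivity Sampling for Clustering Coresets with Applications

Claude

*Autonomous unpublished manuscript*

**Abstract**

A coreset for $(k,z)$-clustering is a reweighted subset of the input that preserves the cost of every set of $k$ centers up to a factor $1\pm\varepsilon$. Optimal coreset sizes have so far been determined one metric at a time. We introduce a complexity measure that yields both upper and lower bounds, and deduce that textbook sensitivity sampling is optimal *among all coresets* in every class of metrics that is closed under products with Euclidean spaces. Under a weaker closure property, which also covers planar graphs and all normed spaces, it is optimal among all importance sampling schemes. Both statements hold for every $z\ge1$, up to polylogarithmic factors in the size, in $k$ and in $\varepsilon$. Evaluating the measure gives the following dimension-free bounds.

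- For $k$-median ($z=1$) and $k$-means ($z=2$) in $\ell_p$, with $1\le p<\infty$ and $q=\max(2,p)$, the optimal coreset size is $\tilde\Theta\big(k\varepsilon^{-q}+\min(k\varepsilon^{-q-z},\,k^{2-2/(q+z)}\varepsilon^{-2})\big)$.
- For curves with $m$ vertices and centers with $\ell$ vertices under the Fréchet distance, $\tilde O(k\ell\varepsilon^{-2-z}\log m)$ points suffice. For large $k$ this is optimal up to logarithmic factors. The previous dimension-free bound was $\tilde O(k\ell^2\varepsilon^{-2-z}\log^2m)$ [Munteanu, Russo, Saulpic, Schwiegelshohn, 2026].

## 1 Introduction

Let $P$ be a finite set of points with positive weights $u_x$ in a metric space. The $(k,z)$-clustering cost of a set $S$ of at most $k$ centers is
$$\mathrm{cost}(P,S)=\sum_{x\in P}u_x\,\mathrm{dist}^z(x,S).$$
The *error* of a reweighted subset $\Omega\subseteq P$ is the least $\varepsilon$ such that
$$|\mathrm{cost}(\Omega,S)-\mathrm{cost}(P,S)|\le\varepsilon\cdot\mathrm{cost}(P,S)\qquad\text{for all }S.$$
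An $\varepsilon$-coreset is a reweighted subset of error at most $\varepsilon$.

The optimal coreset size is known up to logarithmic factors for finite, doubling and Euclidean metrics [9, 10, 11, 14, 15]. Each case needed its own upper bound and its own hard instance. Cohen-Addad, Draganov, Russo, Saulpic and Schwiegelshohn [8] gave a general bound of $\tilde O(k\,d_{\rm VC}\,\varepsilon^{-2})$ for $k$-median, where $d_{\rm VC}$ is the VC dimension of metric balls. They also point out that this parameter does not determine the answer. Hilbert space, for example, has small coresets and infinite VC dimension.

This leaves two questions. Which quantity does determine the coreset size? And does a new metric ever need a new algorithm? We answer both, apart from the low-dimensional settings in which the $\varepsilon^{-2}$ rate of sampling can be beaten.

### 1.1 Our Results

A *space* is a metric space with a nonempty set of admissible centers, by default all of its points. All embeddings below must send admissible centers to admissible centers. For a class $\mathcal M$ of spaces we compare three quantities, each in the worst case over instances in $\mathcal M$.

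- $N_{\rm opt}(k,\varepsilon)$ is the size of the smallest $\varepsilon$-coreset.
- $N_{\rm iid}(k,\varepsilon)$ is the number of draws needed for expected error $\varepsilon$ by importance sampling, that is, by independent draws with inverse-probability weights. The distribution may be chosen optimally for each instance.
- $N_{\rm sens}(k,\varepsilon)$ is the same number for sensitivity sampling (Algorithm 1).

Clearly $N_{\rm opt}\le N_{\rm iid}\le N_{\rm sens}$. We prove converses. In all theorems, $z\ge1$ is a constant, $k\ge2$, $0<\varepsilon\le1/2$ and $\Lambda=\log(2k/\varepsilon)$.

Call $\mathcal M$ *replicable* if, for every finite subset of one of its spaces, any number of isometric copies can be placed arbitrarily far apart in a space of $\mathcal M$. Every nonzero normed space is replicable. So are the weighted planar graphs and the weighted $K_h$-minor-free graphs for $h\ge3$.

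**Theorem 1.1.** *For every replicable class,*
$$N_{\rm sens}(k,\varepsilon)\le C\Lambda^5\,N_{\rm iid}(2k,\varepsilon/C)\quad\text{and}\quad N_{\rm sens}(k,\varepsilon)\le C\Lambda^5\sup_{\varepsilon/C\le\gamma\le1}(\gamma/\varepsilon)^2\,N_{\rm opt}(2k,\gamma).$$

Suppose that coresets of size $f(k,\varepsilon)$ exist for any reason, and that $\varepsilon^2f(k,\varepsilon)$ is nonincreasing in $\varepsilon$. Then sensitivity sampling finds coresets of size $O(\Lambda^5f(2k,\varepsilon/C))$.

For classes of unbounded dimension we can drop the monotonicity condition. Let $X\oplus_p\mathbb R^d$ be the product space with distance $(\mathrm{dist}^p(x,x')+\|\xi-\xi'\|_2^p)^{1/p}$, where $(x,\xi)$ is admissible if $x$ is. Call $\mathcal M$ *product-closed* if there is a $p\in[1,\infty)$ such that, for all $X\in\mathcal M$ and all $d$, every finite subset of $X\oplus_p\mathbb R^d$ embeds isometrically into a space of $\mathcal M$. Such classes are replicable.

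**Theorem 1.2.** *For every product-closed class,*
$$N_{\rm sens}(k,\varepsilon)\le C\Lambda^5\,N_{\rm opt}\big(Ck\Lambda^2,\ \varepsilon/(C\Lambda^3)\big).$$

Finite Euclidean sets embed isometrically into $L_p$, and hence into some $\ell_p^d$ [3]. So for $p<\infty$, the spaces $\ell_p^d$ form a product-closed class, and so do the Schatten-$p$ spaces. The Fréchet, Hausdorff and 2-Wasserstein distances over Euclidean spaces of arbitrary dimension are product-closed with $p=2$, by translating objects in new coordinates.

Theorem 1.2 shows that the algorithm is optimal in all these classes, whether or not the optimal size is known. For $\ell_p$ we compute that size.

**Theorem 1.3.** *Let $1\le p<\infty$, $q=\max(2,p)$ and $1\le z\le q$. For the class $\{\ell_p^d:d\ge1\}$, both $N_{\rm opt}(k,\varepsilon)$ and $N_{\rm sens}(k,\varepsilon)$ are*
$$\tilde\Theta\Big(k\varepsilon^{-q}+\min\big(k\varepsilon^{-q-z},\ k^{2-\frac2{q+z}}\varepsilon^{-2}\big)\Big).$$

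The case $p=2$ is due to [9, 10, 14, 15]. For $p>2$ we are not aware of any published dimension-free bound.

**Theorem 1.4.** *Let $2\le\ell\le m$. Consider curves with at most $m$ vertices in Euclidean spaces of any dimension and centers with at most $\ell$ vertices, under the discrete or continuous Fréchet distance. Then*
$$N_{\rm sens}(k,\varepsilon)=\tilde O\big(k\ell\varepsilon^{-2}\min(k,\varepsilon^{-z})\log m\big).$$
*If $\varepsilon$ is sufficiently small and $k\ge\varepsilon^{-2-z}$, then $N_{\rm opt}(k,\varepsilon)=\Omega(k\ell\varepsilon^{-2-z})$. The same bounds hold for finite point sets under the Hausdorff distance.*

### 1.2 Our Techniques and Related Work

| Metric | Previous upper bound | This paper |
|---|---|---|
| $\ell_1$ | $\min(k\varepsilon^{-4},k^{3/2}\varepsilon^{-2})$, by reduction to $k$-means [9, 10, 16] | $\min(k\varepsilon^{-3},k^{4/3}\varepsilon^{-2})$ |
| $\ell_p^d$, $p>2$ | $kd\varepsilon^{-2}$ [11] | $k\varepsilon^{-p}+\min(k\varepsilon^{-p-1},k^{2p/(p+1)}\varepsilon^{-2})$ |
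| Fréchet | $kd\ell\varepsilon^{-2}\log m$ [8], and $k\ell^2\varepsilon^{-3}\log^2m$ [19] | $k\ell\varepsilon^{-3}\log m$ |

Table 1: Coreset sizes for $k$-median, with polylogarithmic factors suppressed.

**From failed samples to hard instances.** Chaining analyses [4, 8, 9] classify clusters by how expensive they are in a candidate solution. The main loss comes from sample points that contribute $b$ times more than an average point, since they inflate the variance by a factor $b$. We observe that these points lie in at most $k/b$ clusters, whose own centers serve them $b$ times more cheaply. An adversary can therefore afford $b$ copies of them, query one copy and serve the others cheaply. The factor lost in the upper bound thus reappears in the lower bound.

Copies with one active member are the device of Huang, Li and Wu [15] for their Euclidean instance. The new point is that *every* obstacle to sampling can be replicated in this way.

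**Amplification.** Hu, Huang, Li and Xu [14] extended the Euclidean lower bound to small $\varepsilon$. They split points into clouds and test them with pairs of opposite queries, using four-wise independent signs realized as parities of projection levels. We borrow these ideas. Their construction relies on exact distances in a specific instance, whereas we only have inequalities in an unknown metric. We overcome this by letting two complementary solutions compete for every point.

**Scales.** The layering of [8] exploits that one center interacts with few distance scales. A form of this fact, Lemma 2.3(b), is used in both our upper and our lower bounds.

### 1.3 Further Related Work

Sensitivity sampling goes back to Langberg and Schulman [17] and Feldman and Langberg [12]. The closest predecessor of Theorems 1.1 and 1.2 is by Bansal et al. [4]. They prove that a variant of it meets the optimal bounds for Euclidean $k$-means, and they also treat doubling and finite metrics. Their analysis uses nets specific to these spaces. Scale-sensitive shattering originates in learning theory [1], and we rely on the entropy bound of Mendelson and Vershynin [18]. Nath [20] asked for Fréchet coreset lower bounds that grow with the complexity of the curves.

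## 2 Framework

### 2.1 Preliminaries

A *solution* is a nonempty set of at most $k$ admissible centers. We assume that some space of the class has two distinct admissible centers. The constants $C$, and those hidden in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $z$, $p$ and the approximation ratio in Algorithm 1. A tilde hides powers of the logarithm of the expression. Logarithms are binary.

A family $\mathcal F\subseteq[0,1]^I$ *$\gamma$-shatters* $J\subseteq I$ if there are levels $\theta_i$ such that, for every $T\subseteq J$, some $f\in\mathcal F$ has $f_i\le\theta_i$ on $T$ and $f_i\ge\theta_i+\gamma$ on $J\setminus T$. Let $\mathrm{fat}(\mathcal F,\gamma)$ be the largest size of such a set $J$.

**Lemma 2.1** (Theorem 1 of [18]). *There is an absolute constant $C_0\ge1$ such that, for $0<\gamma<1$, every $\mathcal F\subseteq[0,1]^I$ has a $\gamma$-net in the normalized $L_2(I)$ norm of size at most $(2/\gamma)^{C_0\,\mathrm{fat}(\mathcal F,\gamma/C_0)}$.*

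We also use the following consequence of Hölder's inequality, valid for any random variable $W$:
$$\mathbb E|W|\ge(\mathbb EW^2)^{3/2}/(\mathbb EW^4)^{1/2}.\tag{1}$$

### 2.2 The Clustering Dimension: Definitions

**Definition 2.2.** Let $1\le b\le k$ be integers and $0<\gamma\le1$. A *$(k,b,\gamma)$-configuration* is a finite subset $Y$ of a space in $\mathcal M$, together with numbers $0\le r_y<r'_y\le R_y$ for $y\in Y$, with the following properties.

1. **Gap.** $(r'_y)^z-r_y^z\ge\gamma R_y^z$.
2. **Shattering.** For every $T\subseteq Y$ there is a solution $S_T$ with $\mathrm{dist}(y,S_T)\le r_y$ for $y\in T$ and $r'_y\le\mathrm{dist}(y,S_T)\le R_y$ for $y\in Y\setminus T$.
3. **Cheap service.** If $b\ge2$, then $Y$ is divided into at most $k/b$ *parts*. Each part has an admissible *anchor* $a$ with $\mathrm{dist}(y,a)\le b^{-1/z}R_y$ for all its points $y$. Within a part, the radii $R_y$ differ by a factor of at most 2.

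The *clustering dimension* $\mathrm{cdim}(k,\gamma)$ is the supremum of $b|Y|$ over all $b$ and all $(k,b,\gamma)$-configurations. We set
$$\Gamma(k,\varepsilon)=\varepsilon^{-2}\sup_{\varepsilon\le\gamma\le1}\gamma^2\,\mathrm{cdim}(k,\gamma).$$

A single admissible point forms a $(k,k,1)$-configuration: take $r=0$ and let $r'=R$ be its distance to another admissible point. Hence $\Gamma(k,\varepsilon)\ge k\varepsilon^{-2}$.

Write $g_y=r'_y-r_y$. The *scale* $\lambda_y$ of $y$ is the power of two with $r'_y\le\lambda_y<2r'_y$. A center $c$ is *close* to $y$ if $\mathrm{dist}(y,c)\le r_y$.

**Lemma 2.3.** *Every $(k,b,\gamma)$-configuration has the following properties.*

*(a) $zg_y(r'_y)^{z-1}\ge\gamma R_y^z$. Moreover, $g_y\ge\gamma R_y/z$ and $r'_y\ge\gamma R_y$.*

*(b) The points close to a given center have radii $R_y$ within a factor $2z/\gamma$ of each other. They therefore have $O(\log(2/\gamma))$ distinct scales.*

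*(c) If $b\ge2$ and $y$ is not alone in its part, then $g_y\le6b^{-1/z}R_y$. Consequently, $b|Y|\le k$ or $b\lesssim\gamma^{-z}$.*

*Proof.* Part (a) follows from the gap condition and the mean value theorem. For distinct points $y,y'$, the solution $S_{\{y'\}}$ shows that
$$r'_y\le\mathrm{dist}(y,y')+r_{y'}.\tag{2}$$
If one center is close to both points, then $\mathrm{dist}(y,y')\le r_y+r_{y'}$. So (2) gives $\gamma R_y/z\le g_y\le2R_{y'}$, which proves (b). If the two points share a part, adding (2) to its symmetric version gives $g_y+g_{y'}\le2\,\mathrm{dist}(y,y')\le6b^{-1/z}R_y$. Together with (a), this proves (c). □

### 2.3 The Sensitivity Sampling Algorithm

**Algorithm 1** Sensitivity Sampling

1. Compute a constant factor approximation $A=\{a_1,\dots,a_{k'}\}$, $k'\le k$, with nonempty clusters $P_j$. Let $M_j$ be the weight of $P_j$ and let $V=\mathrm{cost}(P,A)$.
2. For $x\in P_j$, set
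$$\mu(x)=\frac{u_x\,\mathrm{dist}^z(x,A)}{2V}+\frac{u_x}{2k'M_j},\qquad w_x=\frac{u_x}{\mu(x)}.$$
If $V=0$, use $\mu(x)=u_x/(k'M_j)$ instead.
3. Draw $x_1,\dots,x_n$ independently from $\mu$, and give the $i$-th draw weight $w_{x_i}/n$.

We use only two properties of this distribution. For $x\in P_j$,
$$w_x\,\mathrm{dist}^z(x,A)\le2V\qquad\text{and}\qquad w_x\le2kM_j.\tag{3}$$

### 2.4 Outline of the Analysis

The following lemmas compare $\Gamma$ with the three sizes. Let $k\ge1$ and $0<\varepsilon\le1/2$.

**Lemma 2.4.** *For a replicable class, $N_{\rm opt}(2k,\gamma/8)\ge\mathrm{cdim}(k,\gamma)/2$. If $k\ge2$, then also $N_{\rm iid}(2k,\varepsilon/48)\ge\Gamma(k,\varepsilon)$.*

**Lemma 2.5.** *For a product-closed class,*
$$N_{\rm opt}\Big(Ck\log^2\tfrac2\varepsilon,\ \frac{\varepsilon}{C\log^3(2/\varepsilon)}\Big)\ge\frac{\Gamma(k,\varepsilon)}4.$$

**Lemma 2.6.** *For every class, $N_{\rm sens}(k,\varepsilon)\le C\Lambda^5\,\Gamma(k,\varepsilon/C)$.*

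*Proof of Theorems 1.1 and 1.2.* Start from Lemma 2.6. Bounding $\Gamma(k,\varepsilon/C)$ by the two statements of Lemma 2.4 gives the two inequalities of Theorem 1.1. Bounding it by Lemma 2.5 gives Theorem 1.2, since $N_{\rm opt}$ is monotone in both arguments. □

## 3 Hard Instances

We describe a reweighted subset by the ratios $\omega_x$ of new weight to old weight, so omitted points have $\omega_x=0$. Its signed error on a solution $S$ is $\sum_x(\omega_x-1)u_x\,\mathrm{dist}^z(x,S)$.

### 3.1 Proof of Lemma 2.4

Fix a $(k,b,\gamma)$-configuration $Y$. Take $b$ far-apart copies of $Y$, each with its anchors and its solutions $S_T$. Give every copy of $y$ the weight $R_y^{-z}$. This instance has $N=b|Y|$ points.

Call one copy active. Let $\hat S_T$ consist of $S_T$ in the active copy and the anchors in all other copies. It has at most $2k$ centers and costs at most $|Y|+(b-1)|Y|/b\le2|Y|$.

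Given $\omega$, let $T$ be the set of active points with $\omega_y<1$. Subtract the signed error on $\hat S_{Y\setminus T}$ from that on $\hat S_T$. The inactive copies cancel, and the active copy contributes at least $\gamma\sum_y|\omega_y-1|$. Averaging over the choice of the active copy gives
$$\text{error}\ \ge\ \frac\gamma4\cdot\frac1N\sum_x|\omega_x-1|.\tag{4}$$
A $\gamma/8$-coreset therefore keeps at least $N/2$ points.

For the second statement, let $\gamma\ge\varepsilon$. We may assume $N\ge2$, because the $(k,k,1)$-configuration dominates those with $N=1$. Under any sampling distribution, at least half of the points have probability $\mu(x)\le\min(1/2,2/N)$.

The number of times such a point is drawn is binomial, with variance $s^2\ge n\mu(x)/2$ and fourth central moment at most $3s^4+s^2$. By (1),
$$\mathbb E|\omega_x-1|\ge\tfrac12(3n\mu(x)+1)^{-1/2},$$
which also holds if $\mu(x)=0$. By (4), the expected error is at least $\gamma/(16\sqrt{6n/N+1})$. If this is at most $\varepsilon/48$, then $n\ge N\gamma^2/\varepsilon^2$. □

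### 3.2 Proof of Lemma 2.5

Fix a $(k,b,\gamma)$-configuration $Y\subseteq X$ with $\gamma\ge\varepsilon$. At the price of a factor 2 in $\gamma^2b|Y|$, we may assume that
$$g_y\le6b^{-1/z}R_y\qquad\text{for all }y\in Y.\tag{5}$$
This is automatic for $b=1$. If $b\ge2$ and $b|Y|>2k$, delete the singleton parts and apply Lemma 2.3(c). Otherwise, replace $Y$ by $k$ far-apart points on a line in a product space, with $r=0$ and $r'=R=1$. These form a $(k,1,1)$-configuration.

**The clouds.** Let $Q=\lceil\gamma^2/\varepsilon^2\rceil$, and let $L$ be the least integer with $2^L>Q^3$. Greedily choose a set $\Sigma\subseteq\{0,1\}^L$ of $Q$ vectors in which every subset of size at most four is linearly independent over $\mathbb F_2$. For uniform $v\in\{0,1\}^L$, the signs $\chi_v(s)=(-1)^{\langle s,v\rangle}$, $s\in\Sigma$, are unbiased and four-wise independent. Here $\langle s,v\rangle\in\{0,\dots,L\}$ is the integer inner product.

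For $h\in\{0,\dots,L\}$, the vectors $(s,1)^{\otimes2}/(L+1)$ and $-(v,-h)^{\otimes2}/(L+1)^2$ have norm at most 1. Pad the two families to unit length, each in its own new coordinate. This gives unit vectors $\xi_s,\zeta_{v,h}\in\mathbb R^d$ with
$$\langle\xi_s,\zeta_{v,h}\rangle=-\frac{(\langle s,v\rangle-h)^2}K,\qquad K=(L+1)^3.$$

**The instance.** We work in $X\oplus_p\mathbb R^d$. Only finitely many points and centers will be used, so the construction transfers to $\mathcal M$.

For every copy index $j\le b$ and every scale $\lambda$ occurring in $Y$, choose an origin $o_{j,\lambda}\in\mathbb R^d$. Place the origins so far apart that, in the queries below, each point is served by a center attached to its own origin. The instance consists of the $b|Y|Q$ points
$$\big(y,\ o_{j,\lambda_y}+\eta g_y\xi_s\big),\qquad j\le b,\ y\in Y,\ s\in\Sigma,$$
with weights $R_y^{-z}$. Here $\eta\in(0,1)$ is a small constant. We have
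$$\|\eta g_y\xi_s-\lambda_y\zeta_{v,h}\|^2=\lambda_y^2+\eta^2g_y^2+2\eta g_y\lambda_y(\langle s,v\rangle-h)^2/K.$$
Let $e_y$ and $e'_y$ be this distance when $|\langle s,v\rangle-h|$ equals $0$ and $1$, respectively. Both lie in $[\lambda_y,2\lambda_y]$, and $(e'_y)^p-e_y^p\asymp\eta g_y\lambda_y^{p-1}/K$. On the other hand, $(r'_y)^p-r_y^p\ge g_y(\lambda_y/2)^{p-1}$. So we can fix $\eta$ such that
$$(e'_y)^p-e_y^p\le(r'_y)^p-r_y^p.\tag{6}$$

**The queries.** Fix an active copy $j$, a vector $v$ and a set $T\subseteq Y$. Put $S^0=S_T$ and $S^1=S_{Y\setminus T}$. For $\pi\in\{0,1\}$, the query $U_\pi$ contains the following centers.

- In the active copy, it contains $(c,\ o_{j,\lambda}+\lambda\zeta_{v,h})$ for all $i\in\{0,1\}$, all $c\in S^i$, all scales $\lambda$ of points close to $c$, and all $h\equiv i+\pi\pmod 2$.
- In each other copy $j'$, it contains $(a,o_{j',\lambda})$ for all anchors $a$ and all scales $\lambda$ occurring in the part of $a$.

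By Lemma 2.3(a) and (b), every center and every anchor is used at $O(\log(2/\gamma))$ scales. So $U_\pi$ has $O(k\log^2(2/\varepsilon))$ centers. An active point costs $O(1)$, and by (5) an inactive point costs $O(1/b)$. Thus $U_\pi$ costs $O(|Y|Q)$.

Consider an active point $(y,s)$. Let $i=0$ if $y\in T$ and $i=1$ otherwise, and put $m_y=\mathrm{dist}(y,S^i)\le r_y$. The center attaining $m_y$ is close to $y$, so it is present at scale $\lambda_y$. Among the centers derived from $S^i$, the smallest $p$-th power of the distance to our point is therefore
$$m_y^p+e_y^p\quad\text{if }\langle s,v\rangle\equiv i+\pi\pmod2,\qquad\qquad m_y^p+(e'_y)^p\quad\text{otherwise}.$$
The centers derived from $S^{1-i}$ give at least $(r'_y)^p+e_y^p$, which by (6) is no smaller. Hence the weighted cost of the point in $U_1$, minus that in $U_0$, equals $(-1)^i\chi_v(s)\,\delta_y$, where
$$\delta_y=R_y^{-z}\Big[\big(m_y^p+(e'_y)^p\big)^{z/p}-\big(m_y^p+e_y^p\big)^{z/p}\Big]\gtrsim\frac{g_y\lambda_y^{z-1}}{KR_y^z}\gtrsim\frac\gamma K.$$
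The last step is Lemma 2.3(a). Note that $\delta_y$ does not depend on $s$.

**The error.** Suppose that a reweighted subset omits at least half of the instance. Activate a copy in which at least half of the points are omitted, and let $W_y(v)=\sum_s(\omega_{y,s}-1)\chi_v(s)$. By four-wise independence and (1),
$$\mathbb E_v\sum_y|W_y(v)|\ge\frac1{\sqrt3}\sum_y\Big(\sum_s(\omega_{y,s}-1)^2\Big)^{1/2}\ge\frac1{\sqrt{3Q}}\sum_{y,s}|\omega_{y,s}-1|\ge\frac{|Y|\sqrt Q}{2\sqrt3}.$$
Choose $v$ attaining this bound, and let $T=\{y:W_y(v)\ge0\}$. The signed errors on $U_1$ and $U_0$ then differ by
$$\sum_y\delta_y|W_y(v)|\gtrsim\gamma|Y|\sqrt Q/K.$$
Both queries cost $O(|Y|Q)$, so the error is $\gtrsim\gamma/(K\sqrt Q)\gtrsim\varepsilon/\log^3(2/\varepsilon)$. A coreset of smaller error must keep at least $b|Y|Q/2$ points. Together with the initial factor 2, this proves the lemma. □

## 4 Concentration Bounds

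We now prove Lemma 2.6. Let $\Gamma=\Gamma(k,\varepsilon/C_0)$, which we may assume is finite, and let $n\ge\Gamma\Lambda^5$. We show that the expected error is $O(\varepsilon)$. The lemma then follows by rescaling $\varepsilon$.

Let $\hat M_j$ be the total sample weight in $P_j$, and let $\Delta=\max_j|\hat M_j/M_j-1|$. By (3), $\hat M_j/M_j$ is an average of $n$ independent variables in $[0,2k]$ with mean 1. Since $\Gamma\ge k\varepsilon^{-2}$, Bernstein's inequality and a union bound give $\mathbb E\Delta\lesssim\varepsilon$.

For a solution $S$, put
$$d_j=\mathrm{dist}(a_j,S),\qquad\Phi(S)=V+\sum_jM_jd_j^z.$$
The triangle inequality and the approximation guarantee imply $\Phi(S)\lesssim\mathrm{cost}(P,S)$. It therefore suffices to bound errors relative to $\Phi(S)$.

### 4.1 Expensive Solutions

Call $S$ *expensive* if $\Phi(S)\ge\varepsilon^{-z}V$, and *cheap* otherwise. For $x\in P_j$, the triangle inequality for powers gives
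$$|\mathrm{dist}^z(x,S)-d_j^z|\le\varepsilon d_j^z+C\varepsilon^{1-z}\mathrm{dist}^z(x,A).$$
By (3), the sample cost of $A$ is at most $2V$. Summing over the input and over the sample, we find that the absolute error on an expensive solution is at most
$$\Delta\Phi(S)+\varepsilon(2+\Delta)\Phi(S)+3C\varepsilon^{1-z}V\lesssim(\Delta+\varepsilon)\Phi(S).$$

### 4.2 Levels of a Cheap Solution

For cheap $S$, let $\phi(S)$ be $\Phi(S)$ rounded up to $V$ times a power of two. It takes $O(\log(2/\varepsilon))$ values. By symmetrization, it remains to show that
$$\mathbb E\sup_{S\text{ cheap}}\frac1n\Big|\sum_{i=1}^n\sigma_i\frac{w_{x_i}\mathrm{dist}^z(x_i,S)}{\phi(S)}\Big|\lesssim\varepsilon,\tag{7}$$
where the $\sigma_i$ are independent uniform signs. Condition on the sample.

For $x_i\in P_j$, let $\beta_i=w_{x_i}d_j^z/\phi(S)$. By (3), $\beta_i\le2k$. Give index $i$ *level* 1 if $\beta_i<4$, and level $b\in\{2,4,8,\dots\}$ if $2b\le\beta_i<4b$. All levels are at most $k$. Let $I_b(S)$ be the set of indices of level $b$.

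A *profile* is a triple $(b,\phi,I)$ such that some cheap $S$ has $\phi(S)=\phi$ and $I_b(S)=I\ne\emptyset$. For a profile, define radii $R_i$ by
$$w_{x_i}R_i^z=\kappa b\phi,\qquad\kappa=3\cdot2^z.$$
Let $\mathcal F_{b,\phi,I}$ be the set of vectors $(\mathrm{dist}^z(x_i,S)/R_i^z)_{i\in I}$ over all such solutions $S$.

**Claim 4.1.**

*(a) Every cheap $S$ satisfies $\sum_bb|I_b(S)|\le(2+\Delta)n$.*

*(b) There are at most $\exp(O((k/b)\log n))$ profiles of level $b$.*

*(c) $\mathcal F_{b,\phi,I}\subseteq[0,1]^I$, and $\mathrm{fat}(\mathcal F_{b,\phi,I},\gamma)\le\mathrm{cdim}(k,\gamma)/b$.*

*Proof.* The level of $i$ is at most $1+\beta_i$, and $\sum_i\beta_i=n\sum_j\hat M_jd_j^z/\phi(S)\le(1+\Delta)n$. This proves (a).

If $P_j$ contains a draw of level $b\ge2$, then (3) gives $M_jd_j^z\ge b\phi(S)/k$. These terms sum to at most $\phi(S)$, so $I_b(S)$ meets at most $k/b$ clusters. This is trivially true for $b=1$ as well. Now sort the draws by cluster, and within a cluster by $w_{x_i}$. Then $I_b(S)$ is a union of at most $k/b$ intervals. As $n\ge1/\varepsilon$, this proves (b).

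For $i\in I$, (3) gives
$$w_{x_i}\mathrm{dist}^z(x_i,S)\le2^{z-1}(\beta_i\phi+2V)\le\kappa b\phi,\qquad w_{x_i}\mathrm{dist}^z(x_i,A)\le\kappa\phi.$$
Thus $\mathrm{dist}(x_i,S)\le R_i$ and $\mathrm{dist}(x_i,A)\le b^{-1/z}R_i$. For $b\ge2$, indices of $I$ in the same cluster have weights, and hence radii, within a factor 2.

A $\gamma$-shattered index set corresponds to distinct points, because repeated draws have equal coordinates in every vector. If $\theta_i$ are the shattering levels, set $r_i^z=\theta_iR_i^z$ and $(r'_i)^z=(\theta_i+\gamma)R_i^z$. With the clusters as parts and the $a_j$ as anchors, we obtain a $(k,b,\gamma)$-configuration. This proves (c). □

### 4.3 Chaining

Let $Z_{b,\phi,I}=\sup_f|\sum_{i\in I}\sigma_if_i|$, where $f$ ranges over $\mathcal F_{b,\phi,I}$. For $\gamma\ge\varepsilon$ we have $\mathrm{cdim}(k,\gamma/C_0)\le\Gamma\varepsilon^2/\gamma^2$. By Claim 4.1(c), Lemma 2.1 and Dudley's entropy integral truncated at $\varepsilon$,
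$$\mathbb E_\sigma Z_{b,\phi,I}\lesssim\varepsilon|I|+\sqrt{|I|}\Big(1+\int_\varepsilon^1\sqrt{\frac{\Gamma\varepsilon^2}{b\gamma^2}\log\frac2\gamma}\,d\gamma\Big)\lesssim\varepsilon|I|+\varepsilon\Lambda^{3/2}\sqrt{\frac{\Gamma|I|}b}.$$
The last step uses $\varepsilon^2\Gamma\ge k\ge b$.

Changing one sign changes $Z_{b,\phi,I}$ by at most 2. By the bounded differences inequality and Claim 4.1(b), the variable
$$G_b=\max_{\phi,I}\frac{(Z_{b,\phi,I}-\mathbb E_\sigma Z_{b,\phi,I})_+}{\sqrt{|I|}}$$
satisfies $\mathbb E_\sigma G_b\lesssim\sqrt{(k/b)\log n}$.

For every cheap $S$, the expression inside the supremum in (7) is at most $\frac\kappa n\sum_bb\,Z_{b,\phi(S),I_b(S)}$. By Claim 4.1(a), this is
$$\lesssim\varepsilon(2+\Delta)+\sqrt{\frac{2+\Delta}n}\sum_b\Big(\varepsilon\Lambda^{3/2}\sqrt\Gamma+\sqrt b\,G_b\Big).$$
The bound no longer depends on $S$, and there are at most $\Lambda$ levels. Its expectation is therefore
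$$\lesssim\varepsilon+\varepsilon\sqrt{\Gamma\Lambda^5/n}+\Lambda\sqrt{k\log(n)/n}\lesssim\varepsilon,$$
since $n\ge\Gamma\Lambda^5\ge k\varepsilon^{-2}\Lambda^5$. This proves (7), and with it Lemma 2.6. □

## 5 Applications

To bound the clustering dimension, it is enough to describe one center at one scale. Fix a configuration. Two of its points have the same *type* if their scales agree and their radii lie in the same dyadic interval. For $o\in Y$, let $B_o$ be the set of points of the same type as $o$ within distance $2\lambda_o$ of it.

**Lemma 5.1.** *Let $Y$ be a $(k,b,\gamma)$-configuration with $n$ points. Suppose that, for each $o\in Y$, every admissible $c$ with $\mathrm{dist}(c,o)\le\lambda_o$ has an $H$-bit description that distinguishes $\mathrm{dist}(y,c)\le r_y$ from $\mathrm{dist}(y,c)\ge r'_y$ for all $y\in B_o$. Then*
$$n\lesssim k(H+\log2n)\log^2(2/\gamma).$$

*Proof.* We encode an arbitrary set $T\subseteq Y$. For each $c\in S_T$, the points close to $c$ have $O(\log^2(2/\gamma))$ types by Lemma 2.3(b). For each such type, record one close point $o$ and the corresponding description of $c$. All close points of that type lie in $B_o$.

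Every point of $T$ is close to some $c\in S_T$, while every other point $y$ has distance at least $r'_y$ from all of $S_T$. So the records determine $T$. As there are $2^n$ sets $T$, the bound follows. □

By Lemma 2.3(a), approximating the distances to within $\gamma R_o/C$ always gives such a description. For example, if balls have VC dimension $d_{\rm VC}$, recording their traces at $O(1/\gamma)$ radii gives $H=O(d_{\rm VC}\gamma^{-1}\log2n)$. For $z=1$, Lemma 2.3(c) then gives $\Gamma=\tilde O(kd_{\rm VC}\varepsilon^{-2})$. This recovers the main bound of [8], for Algorithm 1.

### 5.1 The Spaces $\ell_p$

The following lemma is proved in Appendix A.

**Lemma 5.2.** *Let $x_i,a_i$, $i\le n$, lie in the unit ball of $\ell_p^d$, with $\|x_i-a_i\|\le\rho$. Let $0<\delta\le1$. Put $E=(\rho/\delta)^p$ if $p\ge2$, and $E=\rho/\delta^2$ if $p<2$. Then every $c$ in the unit ball has a description of $O((1+E)\log^2(2n/\delta))$ bits that determines all the numbers $\|x_i-c\|^p-\|a_i-c\|^p$ to within $\delta$.*

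*Proof of Theorem 1.3.* **Upper bound.** Fix a $(k,b,\gamma)$-configuration $Y$ with $\gamma\ge\varepsilon$. By Lemma 2.3(c), we may assume $b\lesssim\gamma^{-z}$.

For $o\in Y$, translate and rescale so that $o=0$ and $\lambda_o=1/2$. Then $R_o>1/4$. For $y\in B_o$ we have $(r'_y)^p-r_y^p\ge g_y(r'_y)^{p-1}\gtrsim\gamma R_o$. It thus suffices to describe all $\|y-c\|^p$ to within $2\delta$, where $\delta=\gamma R_o/C\le1$. There are two ways to do this.

First, record $\|c\|^p$ to within $\delta$, and apply Lemma 5.2 with $a_i=0$ and $\rho=1$. Up to logarithmic factors, this takes $\gamma^{-q}$ bits. This already gives $b|Y|=\tilde O(k\gamma^{-q})$ when $b=1$.

Second, if $b\ge2$, choose a representative $a\in B_o$ from each part that meets $B_o$. Record every $\|a-c\|^p$ to within $\delta$, and apply Lemma 5.2 to the points and their representatives, with $\rho=6b^{-1/z}R_o$. Up to logarithmic factors, this takes $k/b+E$ bits, where
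$$E\lesssim b^{-p/z}\gamma^{-p}\quad(p\ge2),\qquad\qquad E\lesssim b^{-1/z}\gamma^{-2}\quad(p<2).$$
For $b\ge2$, Lemma 5.1 now yields
$$\gamma^2b|Y|=\tilde O\big(\min(k\gamma^{2-q-z},\,k^2\gamma^2)+k\gamma^2bE\big).$$

The minimum is at most $k\varepsilon^{2-q-z}$. It is also at most $k^{2-2/(q+z)}$, the value at which its two terms cross. For $p\ge2$ we have $z\le p$, so $k\gamma^2bE\lesssim k\varepsilon^{2-p}$. For $p<2$ we have $z\le2$, so $1-1/z\le z/(z+2)$ and
$$k\gamma^2bE\lesssim kb^{1-1/z}\lesssim k\min\big(k^{z/(z+2)},\varepsilon^{-z}\big).$$
In every case $\Gamma(k,\varepsilon)$ is bounded by the claimed expression, and Lemma 2.6 applies.

**Lower bound.** We adapt the configuration of [15] to $\ell_q$, whose finite subsets embed isometrically into $\ell_p$. Let $t\ge1$ and $J=\lfloor t^q\rfloor$. Let $e_1,\dots,e_J,f_1,\dots,f_k$ be distinct coordinate vectors. Define points and centers
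$$y_{ij}=te_j+f_i,\qquad c_i=tf_i+\sum_j\sigma_{ij}e_j,$$
where $\sigma_{ij}=1$ if $y_{ij}\in T$ and $\sigma_{ij}=-1$ otherwise. Put $r^q=2(t-1)^q+J-1$.

If $\sigma_{ij}=1$, then $\|y_{ij}-c_i\|=r$. If $\sigma_{ij}=-1$, then every center $c$ satisfies
$$\|y_{ij}-c\|^q\ge r^q+t^q-(t-1)^q\ge r^q+t^{q-1}=:(r')^q.$$
In both cases $\|y_{ij}-c_i\|\le R:=4t$. Since $z\le q$, concavity gives $(r')^z-r^z\gtrsim R^z/t$.

With the anchors $te_j$, this is a $(k,b,1/(Ct))$-configuration of $kJ$ points, both for $b=1$ and for every integer $b\le\min(t^z,k/J)$. Let $\varepsilon$ be small. Taking $t=1/(C\varepsilon)$ and $b=1$ gives $\Gamma(k,\varepsilon)\gtrsim k\varepsilon^{-q}$. Taking $t=\min(1/(C\varepsilon),k^{1/(q+z)})$ and $b=\lfloor t^z\rfloor$ gives
$$\Gamma(k,\varepsilon)\gtrsim kt^{q+z-2}\varepsilon^{-2}\gtrsim\min\big(k\varepsilon^{-q-z},\,k^{2-2/(q+z)}\varepsilon^{-2}\big).$$

Lemma 2.5, applied with $\lfloor k/(C\log^2(2/\varepsilon))\rfloor$ centers and precision $C\varepsilon\log^3(2/\varepsilon)$, turns these bounds into the claimed bound on $N_{\rm opt}(k,\varepsilon)$.

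Two boundary cases remain. If $k\lesssim\log^2(2/\varepsilon)$, the claim is $\tilde\Omega(\varepsilon^{-q})$. This follows from $\mathrm{cdim}(1,8\varepsilon)\gtrsim\varepsilon^{-q}$ and Lemma 2.4. If $\varepsilon$ is bounded below by a constant, the claim is $\tilde\Omega(k)$, which holds for any $k$ distinct points. □

### 5.2 Fréchet and Hausdorff Distances

We combine the greedy subspaces used in [6] with the algebraic counting used in [5, 7]. The bound is linear in $\ell$ because each edge of the center gets its own subspace.

*Proof of Theorem 1.4.* **Upper bound.** We apply Lemma 5.1 to a configuration of $n$ curves. Normalize $\lambda_o=1$ and let $\delta=\gamma/C$, so that $g_y>4\delta$ on $B_o$.

Fix an edge $[c_0,c_1]$ of the center $c$. Both endpoints are within distance 1 of the curve $o$. Hence at most four vertices of $o$ span an affine subspace $W$ within distance 1 of both. Let $\Pi$ be the orthogonal projection onto $W$, and let $v_i=c_i-\Pi c_i$.

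As long as some point $x$ on an edge of a curve in $B_o$ satisfies $|\langle v_i,x-\Pi x\rangle|>\delta\|x-\Pi x\|$ for some $i\in\{0,1\}$, add the endpoints of that edge to $W$ and update $\Pi,v_0,v_1$. Each step decreases $\|v_0\|^2+\|v_1\|^2$ by at least $\delta^2$. So the final $W$ is spanned by $O(\delta^{-2})$ input vertices.

Let $c_\tau=(1-\tau)c_0+\tau c_1$, define $v_\tau$ likewise, and put
$$F(x,\tau)=\|x-\Pi c_\tau\|^2+\|v_\tau\|^2.$$
For $x$ on a curve of $B_o$, this differs from $\|x-c_\tau\|^2$ by $2|\langle v_\tau,x-\Pi x\rangle|\le2\delta\sqrt F$. Thus $\sqrt F$ approximates $\|x-c_\tau\|$ to within $2\delta$.

On each cell of the free-space diagram of a curve $y\in B_o$ and $c$, the function $F$ is a convex quadratic. Once the subspaces are fixed, its coefficients are polynomials of degree at most two in $O(\ell\delta^{-2})$ real parameters. These are, for each edge, the coordinates of $\Pi c_0,\Pi c_1$ in $W$ and the Gram matrix of $v_0,v_1$.

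Let $\theta=(r_y+r'_y)/2$. Ask whether some monotone path crosses the diagram through a staircase of cells, staying in each cell within that cell's set $\{F\le\theta^2\}$. The answer is yes if the Fréchet distance is at most $r_y$, and no if it is at least $r'_y$.

By convexity, as in [2], the answer depends only on the intervals that these sets cut from the sides of the cells. More precisely, it depends on which intervals are empty, and on the order of their endpoints together with $0$ and $1$. Each comparison involves at most two quadratics. By quantifier elimination, it is decided by the signs of $O(1)$ polynomials of constant degree in their coefficients.

Over all $y\in B_o$, we obtain $O(nm^2\ell^2)$ polynomials of constant degree in our parameters. By Warren's theorem [23], $M$ such polynomials in $s$ variables have at most $O(M)^s$ sign patterns. Recording the subspaces and the sign pattern therefore takes
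$$H=O\big(\ell\gamma^{-2}\log(nm)\big)$$
bits. For the discrete Fréchet and Hausdorff distances, treat every vertex as a degenerate edge. Only the comparisons of $F$ with $\theta^2$ at pairs of vertices are then needed.

Lemmas 5.1 and 2.3(c) give $\mathrm{cdim}(k,\gamma)=\tilde O(k\ell\gamma^{-2}\min(k,\gamma^{-z})\log m)$. Lemma 2.6 completes the upper bound.

**Lower bound.** Use the notation of Section 5.1 with $q=2$, and add two coordinate vectors $e_0,f_0$. For $i\le k$, $j\le J$ and $a\le\ell$, let the curves $y_{ija}$ and $c_i$ have as their $h$-th vertices, for $h=1,\dots,\ell$,
$$hMe_0+te_j+f_i+3\cdot\mathbf 1[h=a]f_0\qquad\text{and}\qquad hMe_0+tf_i-tf_0+\sum_j\sigma_{ijh}e_j.$$
As $M\to\infty$, all three distances converge to the maximum distance between corresponding vertices. This maximum is attained at $h=a$, because $(t-1)^2+(t+3)^2>(t+1)^2+t^2$.

As in Section 5.1, the sign $\sigma_{ija}$ therefore controls the squared distance from $y_{ija}$ to its nearest center, with a gap of order $t$. That distance lies between $t$ and $5t$. Take $R=10t$, and use as anchors the curves with vertices $hMe_0+te_j$. For large $M$ and $t^{2+z}\le k$, we obtain a $(k,\lfloor t^z\rfloor,1/(Ct))$-configuration of $k\ell J$ curves. Now apply Lemma 2.4, with $\lfloor k/2\rfloor$ in place of $k$ and $t=1/(8C\varepsilon)$. □

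## 6 A Brief Remark on the Hypotheses

Theorem 1.2 fails for some classes that are merely replicable. On the real line, $k$-median has coresets of size $O(k/\varepsilon)$ [13], whereas importance sampling needs $\Omega(k\varepsilon^{-2})$ draws. Theorem 1.1 shows that, up to logarithms, beating the $\varepsilon^{-2}$ rate is the only way to improve on sensitivity sampling. Determining the optimal size in such spaces needs other tools. Our lower bounds concern reweighted subsets of the input, with arbitrary real weights. We make no claim about other kinds of summaries.

## A Omitted Proofs

### A.1 Proof of Lemma 5.2

The proof combines Maurey's empirical method with rejection sampling from shared randomness, a standard tool in communication complexity. Write $F_i(c)=\|x_i-c\|^p-\|a_i-c\|^p$. We may assume that $\rho\le2$ and that not all of the given points are zero. Suppose first that $p\ge2$.

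**Rounding.** Let $\nu$ be the probability distribution on coordinates with $\nu_j\propto\sum_i(|x_{ij}|^p+|a_{ij}|^p)$. Then $|x_{ij}|^p,|a_{ij}|^p\le2n\nu_j$. Put $K=Cn\delta^{-p}$.

The coordinates with $|c_j|^p>K\nu_j$ have $\nu$-measure at most $1/K$. Restricted to them, every $x_i$ and $a_i$ has norm at most $(2n/K)^{1/p}$. So setting $c$ to zero on these coordinates changes each $F_i$ by $O((n/K)^{1/p})$.

Next, round each remaining $c_j$ towards zero to a multiple of $\delta\nu_j^{1/p}/C$. This moves $c$ by at most $\delta/C$. For large $C$, the two steps together change each $F_i$ by at most $\delta/8$. Afterwards $c_j=\tau_j\nu_j^{1/p}$, where $|\tau_j|^p\le K$ and $\tau_j$ comes from a fixed set of $(2n/\delta)^{O(1)}$ values.

**Estimation.** We have $F_i(c)=F_i(0)+\sum_j\psi_{ij}$, where
$$\psi_{ij}=|x_{ij}-c_j|^p-|a_{ij}-c_j|^p-|x_{ij}|^p+|a_{ij}|^p.$$
Put $m_{ij}=|x_{ij}|+|a_{ij}|+|c_j|$. Integrating the second derivative of $|\cdot|^p$ twice gives
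$$|\psi_{ij}|\lesssim|x_{ij}-a_{ij}|\,|c_j|\,m_{ij}^{p-2}.$$

A *trial* selects coordinate $j$ with probability $|c_j|^p$ and returns $Z_i=\psi_{ij}/|c_j|^p$ for every $i$. With the remaining probability it is empty and returns zero. Then $\mathbb EZ_i=\sum_j\psi_{ij}$. For $p'=p/(p-1)\in(1,2]$, the powers of $|c_j|$ cancel in the $p'$-th moment, and Hölder's inequality gives
$$\mathbb E|Z_i|^{p'}\lesssim\sum_j\big(|x_{ij}-a_{ij}|\,m_{ij}^{p-2}\big)^{p'}\le\rho^{p'}\Big(\sum_jm_{ij}^p\Big)^{\frac{p-2}{p-1}}\lesssim\rho^{p'}.$$

The $p'$-th absolute moment of a sum of independent centered variables is at most twice the sum of their $p'$-th absolute moments [22]. Hence the mean of $s$ trials has error $O(\rho s^{-1/p})$ with probability at least $0.9$. Take the median of $O(\log2n)$ such means. Then $N=O((1+E)\log2n)$ trials estimate all the $F_i$ to within $\delta/8$ with probability at least $0.9$.

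**Encoding.** Draw a sequence of independent coordinates from $\nu$, the same sequence for all $c$. A trial is nonempty with probability $\|c\|^p$. In that case, read unused coordinates from the sequence, accepting $j$ with probability $|\tau_j|^p/K$, until one is accepted. This produces the required distribution and reads at most $K$ coordinates per trial in expectation.

So with probability at least $0.9$, at most $10KN$ coordinates are read in total. Given the sequence, the estimates are determined by the accepted positions and their values $\tau_j$. Recording these takes $B=O(N\log(2n/\delta))$ bits.

Finally, take a maximal $\delta$-separated family of vectors $(F_i(c))_i$ in the maximum norm. Each member is encoded to within $\delta/4$ with probability at least $0.8$. For some fixed sequence, at least half of the members therefore have such an encoding, and these encodings are distinct. The family thus has at most $2^{B+1}$ members. By maximality it is a $\delta$-net, which proves the lemma for $p\ge2$.

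For $p<2$, Schoenberg's theorem [21] gives a map $\Psi$ into Hilbert space with $\Psi(0)=0$ and $\|\Psi x-\Psi y\|_2^2=\|x-y\|_p^p$. It sends the unit ball into the unit ball, and $\|\Psi x_i-\Psi a_i\|_2^2\le2\rho$. Each $F_i(c)$ depends only on the projection of $\Psi c$ onto the span of the points $\Psi x_i,\Psi a_i$. The case $p=2$ now gives the claim. □
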